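\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem*{mccann}{Brenier--McCann Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\h}{\mathbb H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\W}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Isoperimetric regions in products of hyperbolic spaces]
{On Uniqueness and Convexity of Isoperimetric Regions in Arbitrary Products of Hyperbolic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the isoperimetric problem in a product of any number of rank one symmetric spaces of noncompact type and a Euclidean space. We prove that, for every volume, the solution is unique up to isometry and is bounded by a strictly convex sphere, and that the isoperimetric profile is real analytic and strictly concave. We prove the same in every symmetric space of noncompact type, of any rank, among the sets invariant under the isotropy group of a point. We also classify the compact convex constant mean curvature (CMC) hypersurfaces of products of real hyperbolic spaces. These results come from one fact: a convex invariant CMC sphere bounds a graph, in one more dimension, which calibrates it through optimal transport.
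\end{abstract}

\maketitle

\section{Introduction}

A region of a Riemannian manifold is \emph{isoperimetric} if no set of the same volume has smaller perimeter. When its boundary is smooth, it has constant mean curvature (CMC) and is \emph{stable}: the second variation of area is nonnegative for deformations that keep the volume fixed~\cite{bce}. In Euclidean and real hyperbolic spaces the isoperimetric regions are the geodesic balls. In a recent preprint, Kalaj~\cite{kalaj} proved that this holds in all rank one symmetric spaces of noncompact type. In higher rank, geodesic spheres are not CMC, and in general there is no explicit candidate.

Hsiang and Hsiang~\cite{hh} raised the question of uniqueness of isoperimetric regions in noncompact symmetric spaces (see also~\cite{hsiang}). They studied $\h^m\times\R^n$ and $\h^m\times\h^n$, where reflections reduce the problem to an ordinary differential equation for a plane curve. De Lima, Elbert and Nelli~\cite{len} found a gap in their proof of uniqueness for $\h^n\times\R$. They closed it by showing, from an integral formula for the profile curve, that the rotational CMC spheres of that space are nested.

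With three or more factors, as in $\h^2\times\h^2\times\R$, symmetrization leaves a partial differential equation. Its linearization has a negative eigenvalue, so the maximum principle does not compare two solutions. As far as we know, neither uniqueness nor convexity of isoperimetric regions has been established for all volumes in any such product. In this paper we prove both, for any number of factors.

Throughout, $M=X\times\R^d$, where $X$ is a symmetric space of noncompact type and $d\ge0$. Fix $o\in X\times\{0\}$. Let $K_X$ be the identity component of the isotropy group of $X$ at $o$, and set $K=K_X\times O(d)$. \emph{Invariant} means $K$-invariant. We write $|E|$ and $P(E)$ for volume and perimeter, and identify sets that differ by a null set. A \emph{convex domain} is a compact geodesically convex domain with smooth boundary. It is \emph{strictly convex} if all principal curvatures are positive. The mean curvature is their sum. Finally, $h$ is the volume entropy of $M$. For instance, $h^2=\sum(n_i-1)^2$ for $\h^{n_1}\times\dots\times\h^{n_r}\times\R^d$.

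Our first result solves the invariant isoperimetric problem in all these spaces.

\begin{theorem}\label{th1}
For each $V>0$, there is exactly one invariant convex domain $\Omega_V\subset M$ of volume $V$ with CMC boundary. Furthermore:
\begin{itemize}
\item[\bf A)] Every invariant set $E$ of volume $V$ satisfies $P(E)\ge P(\Omega_V)$, with equality only for $E=\Omega_V$.
\item[\bf B)] The boundary of $\Omega_V$ is a strictly convex real analytic sphere, which depends analytically on $V$. Its mean curvature $H(V)$ satisfies $H'<0$ and maps $(0,\infty)$ onto $(h,\infty)$.
\end{itemize}
\end{theorem}

For products of rank one spaces, the invariance hypothesis can be removed.

\begin{theorem}\label{th2}
Let $M=Y_1\times\dots\times Y_r\times\R^d$, where $r\ge1$, $d\ge0$, and each $Y_i$ is a real, complex, quaternionic or octonionic hyperbolic space, of any dimension and scale. Then, for every $V>0$, the strictly convex domain $\Omega_V$ is, up to isometries, the only isoperimetric region of volume $V$. The isoperimetric profile $\mathcal I(V)=P(\Omega_V)$ is real analytic and satisfies $\mathcal I''<0$.
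\end{theorem}

Kalaj's theorem is used only for the factors that are not real hyperbolic spaces. The case $\h^n\times\R$ recovers the uniqueness and stability theorems of~\cite{len} for that space. We also obtain a theorem of Jellett--Liebmann type.

\begin{theorem}\label{th3}
Suppose that all the $Y_i$ are real hyperbolic spaces. Then a convex domain of $M$ whose boundary has constant mean curvature $H$ exists if and only if $H>h$. It is unique up to isometries and isoperimetric. In particular, its boundary is stable.
\end{theorem}

Let us describe the method. Over an invariant convex domain $\Omega$ with CMC boundary, we solve the Dirichlet problem
\begin{equation}\label{dome}
-\dv\frac{\nabla\phi}{\sqrt{1+|\nabla\phi|^2}}=H+\frac1{\phi\sqrt{1+|\nabla\phi|^2}},\qquad \phi|_{\partial\Omega}=0.
\end{equation}
Formally, this is the CMC equation for a hypersurface of revolution in $M\times\R^N$ with $N=0$. For a Euclidean ball the solution is a hemisphere. We prove that $\phi^2+|x|^2$ is concave on a maximal flat. This concavity is exactly what makes a transport comparison between $\Omega$ and any invariant competitor sharp. Thus every convex invariant CMC domain is a strict minimizer, although none is known explicitly, and the continuity method produces one for each volume.

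The concavity proof adapts the convex envelope method of Alvarez, Lasry and Lions~\cite{all}, which is related to Korevaar's maximum principle~\cite{korevaar}. The comparison descends from the transport proof of the Euclidean isoperimetric inequality (see~\cite{fmp}) and from Cordero-Erausquin's proof of the logarithmic Sobolev inequality~\cite{cordero}. The closest result for weights is due to Cabr\'e, Ros-Oton and Serra~\cite{crs}. It concerns homogeneous weights in cones, for which the minimizers are round.

We do not prove that isoperimetric regions are invariant when $X$ has an irreducible factor of higher rank. Theorem~\ref{th1} reduces the uniqueness problem in such spaces to that question. Nor do we prove that the $\Omega_V$ are nested, a property that our argument does not need.

Section~\ref{sec2} collects facts on invariant hypersurfaces, symmetrization and transport. Section~\ref{sec3} contains three lemmas on equation~\eqref{dome}, from which Theorems~\ref{th1}--\ref{th3} are derived in Section~\ref{sec4}.

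\section{Invariant Hypersurfaces, Symmetrization and Transport}\label{sec2}

We use the standard polar decomposition of $M$ (see~\cite{helgason}). Write $\dim M=n+1$. Identify a maximal flat through $o$ with a Euclidean space $\fa=\fa_X\oplus\R^d$ of dimension $k$. The letter $\alpha$ runs over the positive roots. They span $\fa_X$, and their multiplicities $m_\alpha\ge1$ satisfy $k+\sum m_\alpha=n+1$. Let $e_\alpha$ be a unit normal to the wall $\ker\alpha$. The reflections $s_\alpha$ in the walls generate the Weyl group $\W$, and $\fa^+$ is the chamber where all $\alpha>0$. Set
\[
w(x)=\prod_\alpha|\sinh\alpha(x)|^{m_\alpha},\qquad \psi=\log w .
\]
Then $w$ is locally Lipschitz, and $h=|\sum m_\alpha\alpha|$.

An invariant set $E$ is determined by its section $E_0=E\cap\fa$, which is invariant under $\W\times O(d)$. Up to a common constant, which we absorb in the measures, $|E|=\int_{E_0}w$ and, for smooth boundaries, $P(E)=\int_{\partial E_0}w$.

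Along $\fa$, the unit normal $N$ of an invariant hypersurface is tangent to $\fa$. Its principal curvatures are those of its section, whose shape operator we call $A_0$, together with
\begin{equation}\label{kappa}
\kappa_\alpha=\alpha(N)\coth\alpha(x),\qquad\text{with multiplicity } m_\alpha .
\end{equation}
On $\ker\alpha$, one has $\alpha(N)=0$, and $\kappa_\alpha$ is the limit value $A_0(e_\alpha,e_\alpha)$. It follows that an invariant domain is (strictly) convex if and only if its section is.

Let $A$ be the full shape operator and $\cH=\tr A$. Since $\Ric(N)=-\sum m_\alpha\alpha(N)^2$, we have
\begin{equation}\label{q}
q:=|A|^2+\Ric(N)=|A_0|^2+\sum_\alpha\frac{m_\alpha\kappa_\alpha^2}{\cosh^2\alpha(x)}\ \ge\ c_0\cH^2 ,
\end{equation}
where $c_0>0$ depends only on the dimension and on a bound for the $|\alpha(x)|$. The same holds for invariant hypersurfaces of $M\times\R$.

The Jacobi operator and the index form of a compact CMC hypersurface are $L=\Delta+q$ and $Q(f,g)=-\int fLg$. Under a deformation with outward normal speed $f$, the mean curvature has derivative $-Lf$. If the deformation preserves volume, the second derivative of area is $Q(f,f)$.

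Next, write $M=Y\times M'$, where $Y$ is a Euclidean or rank one factor. Among the sets of given finite volume in $Y$, the balls, and only they, have least perimeter. This is classical for constant curvature and is \cite[Theorem 1.1]{kalaj} otherwise. The \emph{Schwarz symmetrization} $E^s$ of $E\subset M$ replaces each slice $E_z\subset Y$, $z\in M'$, with the ball of equal volume centered at $o$. It satisfies
\begin{equation}\label{schwarz}
|E^s|=|E|,\qquad P(E^s)\le P(E).
\end{equation}
For smooth bounded sets this follows from~\cite{mhh}, and the general case follows by approximation. We need the case of equality.

\begin{proposition}\label{rigid}
If $E^s$ is a strictly convex domain and $P(E)=P(E^s)$, then $E$ is the image of $E^s$ under an isometry of $Y$.
\end{proposition}

\begin{proof}
By strict convexity, the slices of $E^s$ have radius $\varrho(z)$, where $\varrho$ is smooth, positive and bounded on a connected open set $U\subset M'$, and are null elsewhere. Let $\sigma(t)$ be the area of a sphere of radius $t$ in $Y$, and set $\theta=(1+|\nabla\varrho|^2)^{-1/2}$. Then $P(E^s)=\int_U\sigma(\varrho)/\theta$.

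Let $(N_Y,N')$ be the outer normal on the reduced boundary $\partial^*E$. For a bounded smooth function $f$ on $Y$, put $m_f(z)=\int_{E_z}f$. For every test vector field $\xi$ on $U$,
\begin{equation}\label{mf}
\int_U m_f\dv\xi=\int_{\partial^*E}f\,\xi\cdot N' .
\end{equation}
Take a cutoff function $0\le\chi\le1$ on $U$. By the coarea formula and \eqref{mf} with $f=1$,
\[
P(E)\ge\int_{\partial^*E}\chi\theta\,(|N_Y|-\nabla\varrho\cdot N')
=\int_U\chi\theta\big(P(E_z)+\sigma(\varrho)|\nabla\varrho|^2\big)
\ge\int_U\chi\,\frac{\sigma(\varrho)}{\theta}.
\]
Let $\chi\uparrow1$. Equality forces almost every $E_z$ to be a ball, with center $y(z)$ say, and forces $N'=-|N_Y|\nabla\varrho$ over $U$. Then \eqref{mf} gives $\nabla m_f=\big(\int_{\partial E_z}f\big)\nabla\varrho$.

Let $f$ be a bounded harmonic function if $Y$ is not Euclidean, and let $f(y)=e^{i\lambda\cdot y}$ with $|\lambda|$ small if it is. By the mean value property, $m_f=f(y(z))\mu(\varrho)$ and $\int_{\partial E_z}f=f(y(z))\mu'(\varrho)$, for a smooth function $\mu$ with $\mu(\varrho)>0$. Hence $f(y(z))$ has zero distributional gradient. Countably many such $f$ separate the points of $Y$, so $y(z)$ is constant.
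\end{proof}

Finally, we recall the following result from \cite{brenier,mccann1,mccann2}. Hessians of convex functions are understood in the sense of Alexandrov.

\begin{mccann}
Let $f,g\ge0$ be integrable functions on $\R^k$ with the same positive integral. There is a convex function $v$ whose gradient pushes $f\,dp$ forward to $g\,dy$, and $\nabla v$ is unique $f\,dp$-almost everywhere. At $f\,dp$-almost every $p$, the Hessian $\nabla^2v(p)$ is positive definite and
\[
f(p)=g(\nabla v(p))\det\nabla^2v(p).
\]
Moreover, at $\nabla v(p)$ the Legendre transform of $v$ has gradient $p$ and Hessian $(\nabla^2v(p))^{-1}$.
\end{mccann}

\section{Three Lemmas}\label{sec3}

In this section, $\Omega$ is an invariant convex domain whose boundary has constant mean curvature $H$. Since $\Omega$ is compact, $H>0$. Its section $\Omega_0$ has compact real analytic boundary, which therefore contains no segment. To a positive function $\phi$ we associate
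\[
W=\sqrt{1+|\nabla\phi|^2},\qquad \zeta=-\frac{\nabla\phi}{W},\qquad \beta=\frac1{\phi W},\qquad \eta=\frac{\phi^2}2 .
\]
Thus $\beta^{-2}=2\eta+|\nabla\eta|^2$ and $\zeta=-\beta\nabla\eta$, and \eqref{dome} reads $\dv_M\zeta=H+\beta$.

\begin{lemma}\label{lem1}
There is an invariant function $\phi$, continuous on $\Omega$, smooth and positive in its interior and zero on $\partial\Omega$, such that $\dv_M\zeta=H+\beta$ and $\inf\beta>0$.
\end{lemma}

\begin{proof}
Let $\delta$ be the distance to $\partial\Omega$. Off the cut locus, let $\cH_\delta=-\Delta\delta$ be the mean curvature of its level sets. The Riccati equation and \eqref{q} give $\partial_\delta\cH_\delta=q\ge c_0\cH_\delta^2$, so $\cH_\delta\ge H+c_0H^2\delta$. For $\bar\phi=\sqrt{2\Lambda\delta}$ we have $\bar\beta=(\Lambda^2+2\Lambda\delta)^{-1/2}$, and
\begin{equation}\label{barrier}
\dv_M\bar\zeta-\bar\beta=\Lambda\bar\beta\,\cH_\delta-2\Lambda\delta\bar\beta^3
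\ge(H+c_0H^2\delta)\Big(1-\frac\delta\Lambda\Big)-\frac{2\delta}{\Lambda^2}\ge H
\end{equation}
if the constant $\Lambda$ is large. Fix such a $\Lambda$.

For small $\varepsilon>0$ and $\sigma\in[0,1]$, consider invariant positive solutions of
\begin{equation}\label{approx}
\dv_M\zeta=\sigma(H+\beta)\ \text{ in }\{\delta>\varepsilon\},\qquad
\phi=\sqrt{2\Lambda\varepsilon}\ \text{ on }\{\delta=\varepsilon\}.
\end{equation}
For $\sigma=0$ a constant is a solution. Since $\beta$ decreases when $\phi$ increases, the linearized Dirichlet problem is invertible. So the set of $\sigma$ for which \eqref{approx} is solvable is open. We now derive a priori estimates.

The minimum principle gives $\phi\ge\sqrt{2\Lambda\varepsilon}$. Suppose that $\phi-\bar\phi$ has a positive maximum. At that point $\delta$ is touched from below by a smooth function, so the point is not in the cut locus. There we have $\nabla\phi=\nabla\bar\phi$, $\dv_M\zeta\ge\dv_M\bar\zeta$ and $\beta<\bar\beta$, which contradicts \eqref{barrier} and \eqref{approx}. Hence
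\[
\Lambda\varepsilon\le\eta\le\Lambda\delta ,
\]
and therefore $\beta^{-2}\le\Lambda^2+2\Lambda\varepsilon$ on $\{\delta=\varepsilon\}$.

The graph $t=\phi$ in $M\times\R$ has mean curvature $\cH=\sigma(H+\beta)$, and the vertical component of its upward normal is $N_t=\beta t$. On the graph, $\Delta t=-\cH N_t$ and $\Delta N_t+qN_t=\nabla\cH\cdot\nabla t$. These give
\[
\Delta\beta+\frac{2-\sigma}{t}\,\nabla t\cdot\nabla\beta=\beta(\cH\beta-q).
\]
At an interior minimum of $\beta$, \eqref{q} yields $\cH\beta\ge c_0\cH^2$. Thus
\begin{equation}\label{betabound}
\beta\ge\min\{c_0\sigma H,\ (\Lambda^2+2\Lambda\varepsilon)^{-1/2}\}.
\end{equation}
This bounds $W=1/(\beta\phi)$ when $\sigma$ stays away from $0$. The standard estimates for quasilinear equations \cite[Chapters 6 and 13]{gt} then show that \eqref{approx} is solvable for $\sigma=1$.

Take $\sigma=1$ and a ball of center $z$ and radius $r$ in $\{\delta>\varepsilon\}$. For small $\tau>0$, independent of $\varepsilon$, the function $\tau(r^2-\dist_z^2)$ has $\dv_M\zeta<H$ on the ball. So it lies below $\phi$. Hence $\phi$ is locally bounded away from zero, and $W$ is locally bounded, uniformly in $\varepsilon$. As $\varepsilon\to0$, a subsequence converges smoothly in the interior. The limit satisfies $0<\phi\le\bar\phi$ there, and $\inf\beta>0$ by \eqref{betabound}.
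\end{proof}

From now on we work in $\fa$, where $\dv$, $\nabla$ and $D$ are Euclidean. Set
\[
G=\tfrac12(\phi^2+|x|^2),\qquad c=\nabla G,\qquad B=-\nabla^2G,\qquad R=1/\beta,\qquad a=I-\zeta\zeta^{T}.
\]
Then $\zeta=(x-c)/R$ and $R^2=\phi^2+|x-c|^2$. So the graph of $\phi$ is tangent at $x$ to the sphere of $\fa\times\R$ with center $(c,0)$ and radius $R$. Differentiation gives $\nabla R=B\zeta$ and
\begin{equation}\label{Dzeta}
D\zeta=\beta(I+aB).
\end{equation}
The equation of Lemma~\ref{lem1} becomes $\mathcal F[\phi]=H$, where
\[
\mathcal F[\phi]=\dv\zeta+\sum m_\alpha\kappa_\alpha-\beta .
\]
Here $\kappa_\alpha=\alpha(\zeta)\coth\alpha(x)$ if $\alpha(x)\ne0$, and $\kappa_\alpha=-\nabla^2\phi(e_\alpha,e_\alpha)/W$ otherwise. The operator $\mathcal F$ makes sense for any positive function whose gradient at $x$ is tangent to the walls through $x$. For a fixed gradient, it is nonincreasing in the Hessian and strictly increasing in the value of the function. By \eqref{Dzeta},
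\begin{equation}\label{F}
R\,\mathcal F[\phi]=k-1+\tr(aB)+\sum m_\alpha\theta_\alpha,
\end{equation}
where
\[
\theta_\alpha=\begin{cases}\alpha(x-c)\coth\alpha(x)&\text{if }\alpha(x)\ne0,\\ 1+B(e_\alpha,e_\alpha)&\text{if }\alpha(x)=0.\end{cases}
\]
We shall use the even function $j(t)=t\coth t$, with $j(0)=1$. It satisfies $j''>0$ on $\R$.

\begin{lemma}\label{lem2}
The function $G$ is concave on $\Omega_0$. Consequently:
\begin{itemize}
\item[\rm i)] $\alpha(\zeta)\ge\beta\alpha(x)$ in $\fa^+$, and $\beta$ and all $\kappa_\alpha$ are bounded.
\item[\rm ii)] $\zeta$ extends continuously to $\partial\Omega_0$, where $\zeta=N$, and $\Omega$ is strictly convex.
\item[\rm iii)] $p=-\nabla\phi$ is a diffeomorphism from the interior of $\Omega_0$ onto $\fa$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\widehat G$ be the concave envelope of $G$ on $\Omega_0$, and let $\widehat\phi=(2\widehat G-|x|^2)^{1/2}\ge\phi$. This function is $\W$-invariant and upper semicontinuous. It vanishes on $\partial\Omega_0$, because all boundary points are extreme. Suppose that $\widehat\phi-\phi$ has a positive maximum. It is attained at an interior point $\bar x$, which we take in the closure of $\fa^+$. We shall touch $\widehat\phi$ from below at $\bar x$, to second order, by a function $\tilde\phi$ with $\mathcal F[\tilde\phi]\le H$.

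\smallskip\noindent\emph{The contact points.}
Let $\ell\ge\widehat G$ be an affine function with $\ell(\bar x)=\widehat G(\bar x)$. For the rest of this argument, $c$ is its gradient and $R^2=2\ell(0)+|c|^2$. Then
\begin{equation}\label{ball}
2(\ell-G)=R^2-\phi^2-|x-c|^2\ge0\quad\text{on }\Omega_0 .
\end{equation}
Write $\bar x=\sum\lambda_ix_i$ as a finite convex combination, with $\lambda_i>0$ and $G(x_i)=\ell(x_i)$. By averaging, we may assume that both $\ell$ and this combination are invariant under the stabilizer of $\bar x$ in $\W$. Set
\[
\zeta_i=\frac{x_i-c}R,\quad a_i=I-\zeta_i\zeta_i^T,\qquad \bar\zeta=\frac{\bar x-c}R,\quad \bar a=I-\bar\zeta\bar\zeta^T .
\]
Note that $|\zeta_i|\le1$, and that $|\bar\zeta|<1$ because $\widehat\phi(\bar x)>0$.

If $x_i$ is an interior point, then $\nabla G(x_i)=c$ and $B_i:=B(x_i)\ge0$. If $x_i\in\partial\Omega_0$, then \eqref{ball} shows that $\zeta_i=N(x_i)$ and that $B_i:=RA_0-I\ge0$ on the tangent space. We extend this $B_i$ by zero in the normal direction. In both cases
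\begin{equation}\label{vertex}
k-1+\tr(a_iB_i)+\sum m_\alpha\theta_{\alpha,i}=RH ,
\end{equation}
where $\theta_{\alpha,i}$ is formed from $x_i,c,B_i$. At an interior point this is \eqref{F}. At a boundary point it is the CMC equation of $\partial\Omega$, by \eqref{kappa}. In both cases, too, $\alpha(x_i)=0$ implies $\alpha(c)=0$.

\smallskip\noindent\emph{The test function.}
Let $F$ be the span of the vectors $x_i-\bar x$, and let $\Pi$ be the orthogonal projection onto $F^\perp$. Write $\zeta_i=\nu+\nu_i$, where $\nu=\Pi\bar\zeta$ and $\nu_i\in F$. Define
\[
\Theta_i=\Pi-\frac{\nu_i\nu^T}{1-|\nu|^2},\qquad \widetilde B=\sum\lambda_i\,\Theta_i^TB_i\Theta_i .
\]
If $x_i\in\partial\Omega_0$, then $|\nu_i|^2=1-|\nu|^2$, so $\Theta_i$ takes values in $\zeta_i^\perp=T_{x_i}\partial\Omega_0$. Thus, for small $z\in F^\perp$, we can choose points $x_i(z)=x_i+\Theta_iz+O(|z|^2)$ in $\Omega_0$, depending smoothly on $z$ and lying on $\partial\Omega_0$ when $x_i$ does. By Taylor's formula and \eqref{ball},
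\[
(\ell-G)(x_i(z))=\tfrac12B_i(\Theta_iz,\Theta_iz)+o(|z|^2).
\]

The map $(z,\lambda')\mapsto\sum\lambda_i'x_i(z)$, where $\sum\lambda_i'=1$, is a submersion at $(0,\lambda)$. Hence, for small $y\in\fa$, we can write $\bar x+y=\sum\lambda_i'x_i(z)$ with $\lambda'=\lambda+O(|y|)$. Applying $\Pi$ gives $z=\Pi y+O(|y|^2)$. Since $\widehat G$ is concave and $\Theta_i\Pi=\Theta_i$,
\begin{equation}\label{touch}
\widehat G(\bar x+y)\ge\widetilde G(\bar x+y)-o(|y|^2),\qquad
\widetilde G(\bar x+y):=\ell(\bar x+y)-\tfrac12\widetilde B(y,y).
\end{equation}
Let $\tilde\phi=(2\widetilde G-|x|^2)^{1/2}$. At $\bar x$, the quantities in \eqref{F} for $\tilde\phi$ are $R$, $\bar a$, $\widetilde B$, and numbers $\tilde\theta_\alpha$ formed from $\bar x,c,\widetilde B$.

\smallskip\noindent\emph{The inequality $\mathcal F[\tilde\phi](\bar x)\le H$.}
Using $\Pi\bar a\Pi=\Pi-\nu\nu^T$ and $|\nu_i|^2\le1-|\nu|^2$, we compute
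\[
a_i-\Theta_i\bar a\Theta_i^T=(I-\Pi)-\frac{\nu_i\nu_i^T}{1-|\nu|^2}\ge0 .
\]
As $B_i\ge0$, it follows that $\tr(\bar a\widetilde B)\le\sum\lambda_i\tr(a_iB_i)$. By \eqref{vertex}, it remains to show that $\tilde\theta_\alpha\le\sum\lambda_i\theta_{\alpha,i}$ for each $\alpha$.

For $x=\bar x$ or $x=x_i$, we have $\ell(s_\alpha x)\ge\widehat G(x)=\ell(x)$, that is, $\alpha(c)\alpha(x)\le0$. Also $\alpha(c)=0$ if $\alpha(\bar x)=0$. So $\alpha(c)\le0$, and there are three cases.
\begin{itemize}
\item Suppose $\alpha(c)<0$. Then all $\alpha(x_i)>0$. The inequality follows from the convexity of $j(t)-\alpha(c)\coth t$ on $(0,\infty)$.
\item Suppose $\alpha(c)=0$ and some $\alpha(x_i)\ne0$. Then $\theta_{\alpha,i}\ge j(\alpha(x_i))$ for all $i$, so $\sum\lambda_i\theta_{\alpha,i}\ge j(\alpha(\bar x))$. The last number equals $\tilde\theta_\alpha$. This is clear if $\alpha(\bar x)\neq0$. If $\alpha(\bar x)=0$, the set of the $x_i$ is $s_\alpha$-invariant, so $e_\alpha\in F$ and $\widetilde B(e_\alpha,e_\alpha)=0$.
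\item Suppose $\alpha(c)=0$ and all $\alpha(x_i)=0$. Then $e_\alpha$ is orthogonal to $F$ and to $\nu$. So $\Theta_ie_\alpha=e_\alpha$, and equality holds.
\end{itemize}

By \eqref{touch} and the choice of $\bar x$, at that point we have $\tilde\phi>\phi$, $\nabla\tilde\phi=\nabla\phi$ and $\nabla^2\tilde\phi\le\nabla^2\phi$. Hence $\mathcal F[\tilde\phi]>\mathcal F[\phi]=H$, a contradiction. So $G$ is concave.

\smallskip\noindent\emph{The consequences.}
We return to $c=\nabla G$ and $R=1/\beta$. Since $G$ is concave and $\W$-invariant, $\alpha(c)\le0$ in $\fa^+$. Thus $\alpha(\zeta)=\beta\alpha(x-c)\ge\beta\alpha(x)$ there, and $\theta_\alpha\ge1$. Now \eqref{F} gives $\beta\le H/n$ and $0<\kappa_\alpha=\beta\theta_\alpha\le H$. This proves (i).

By concavity, \eqref{ball} holds for the tangent sphere at every interior point $x$. The radii $R$ lie between two positive constants. As $x\to x_0\in\partial\Omega_0$, any limit of these spheres gives a ball of $\fa$ that contains $\Omega_0$ and has $x_0$ on its boundary. Hence $\zeta\to N(x_0)$ and $A_0\ge\inf\beta>0$. This proves (ii).

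Finally, $p=(x-c)/\phi$ satisfies
\begin{equation}\label{Dp}
Dp=(B+I+pp^T)/\phi=(B+a^{-1})/\phi>0,
\end{equation}
and $|p|\to\infty$ at the boundary by (ii). This proves (iii).
\end{proof}

\begin{lemma}\label{lem3}
There is a constant $c_1=c_1(\Omega)>0$ with the following property. Let $E$ be an invariant set with $|E|=|\Omega|$, and let $\chi\colon X\to[-1,1]$ be $K_X$-invariant and $1$-Lipschitz. Regarding $\chi$ as a function on $M$, we have
\[
P(E)-P(\Omega)\ge c_1\Big(\int_E\chi-\int_\Omega\chi\Big)^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $E$ is open and bounded, with smooth boundary. Indeed, if $P(E)<\infty$, approximate the characteristic function of $E$ strictly in $BV$ by smooth functions of compact support. Average them over $K$ and take suitable level sets. Then restore the volume by flowing for a short time along a fixed compactly supported invariant vector field with nonzero flux through $\partial^*E$.

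By Lemma~\ref{lem2}-(ii) and the divergence theorem,
\begin{equation}\label{POmega}
P(\Omega)=\int_{\Omega_0}(\dv\zeta+\zeta\cdot\nabla\psi)\,w .
\end{equation}

Let $\nabla v$ be the Brenier--McCann map from $p_\#(w\,dx|_{\Omega_0})$ to $w\,dx|_{E_0}$. By Lemma~\ref{lem2}-(iii), the first measure has positive density almost everywhere on $\fa$. So $v$ is finite and Lipschitz, and it is $\W$-invariant by uniqueness. The bounded map $S=\nabla v\circ p$ pushes $w\,dx|_{\Omega_0}$ forward to $w\,dx|_{E_0}$, and it preserves each chamber up to null sets. With $J=\nabla^2v(p)\,Dp$, the Jacobian equation is
\begin{equation}\label{MA}
\log\det J+\psi(S)-\psi(x)=0\quad\text{a.e. in }\Omega_0 .
\end{equation}

\begin{claim}\label{cl1}
$\displaystyle P(E)\ge\int_{\Omega_0}\big(\tr(D\zeta\,J^{-1})+\zeta\cdot\nabla\psi(S)\big)\,w$.
\end{claim}

For a smooth $\W$-invariant convex function $u$ on $\fa$, let $Z=\nabla u/\sqrt{1+|\nabla u|^2}$. Then $|Z|<1$, and both $\dv Z$ and $Z\cdot\nabla\psi$ are nonnegative. The divergence theorem gives
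\[
P(E)\ge\int_{E_0}(\dv Z+Z\cdot\nabla\psi)\,w .
\]
By mollification and Fatou's lemma, this also holds for Lipschitz $\W$-invariant convex functions, with the Alexandrov Hessian. Apply it to $u_i(y)=\max_{|p|\le i}(p\cdot y-v(p))$. Near each point of $E_0$, these functions eventually coincide with the Legendre transform $u$ of $v$. By Fatou's lemma again, the inequality holds for $u$. For this $u$ we have $Z\circ S=\zeta$ and $DZ\circ S=D\zeta\,J^{-1}$ almost everywhere. The change of variables $y=S(x)$ proves Claim~\ref{cl1}.

Now define
\[
T=D\zeta-\beta I=\beta aB,\qquad b=\beta\nabla\psi+(\nabla^2\psi)\zeta .
\]
By \eqref{Dp} and Lemma~\ref{lem2},
\begin{equation}\label{pos}
Dp\;T=\beta(BaB+B)/\phi\quad\text{is symmetric and nonnegative.}
\end{equation}
By Lemma~\ref{lem2}-(i), $|b|\le C\sum|\sinh\alpha|^{-1}$, so $wb$ is bounded. Also $B$ is integrable, because $G$ is concave and Lipschitz.

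\begin{claim}\label{cl2}
$\displaystyle\int_{\Omega_0}\big(\tr(T(J-I))-b\cdot(S-x)\big)\,w\le0$.
\end{claim}

Differentiating $\dv\zeta+\zeta\cdot\nabla\psi-\beta=H$ gives $\sum_i\partial_i(wT_{ij})=-wb_j$ off the walls. Hence, for a smooth bounded vector field $\xi$ in the interior of $\Omega_0$, the locally Lipschitz field $wT\xi$ satisfies
\[
\dv(wT\xi)=w\big(\tr(T\,D\xi)-b\cdot\xi\big)\quad\text{a.e.}
\]
Multiply by $\gamma(\eta/\tau)$, where $\gamma$ increases smoothly from $0$ on $[0,1]$ to $1$ on $[2,\infty)$, and integrate by parts. Since $1-|\zeta|^2=2\eta\beta^2$, we have
\[
\nabla\eta\cdot T\xi=-2\eta\beta^2\,\zeta\cdot B\xi .
\]
So the term containing $\gamma'$ is at most $C\sup|\xi|\int_{\{\eta<2\tau\}}|B|$, which tends to $0$ with $\tau$.

Take $\xi=\nabla v_\varepsilon\circ p-x$, where $v_\varepsilon$ is a mollification of $v$. By \eqref{pos}, $\tr(T\,\nabla^2v_\varepsilon(p)\,Dp)\ge0$. Letting $\tau\to0$, we get
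\[
\int_{\Omega_0}\tr\big(T\,\nabla^2v_\varepsilon(p)\,Dp\big)\,w=\int_{\Omega_0}\big(\tr T+b\cdot(\nabla v_\varepsilon\circ p-x)\big)\,w .
\]
As $\varepsilon\to0$, Fatou's lemma on the left and dominated convergence on the right prove Claim~\ref{cl2}.

Subtract \eqref{POmega} from Claim~\ref{cl1}. Add the integral in Claim~\ref{cl2} to the right side, and add $\beta$ times \eqref{MA} to the integrand. The result is
\begin{equation}\label{deficit}
P(E)-P(\Omega)\ge\int_{\Omega_0}(\mathcal D_1+\mathcal D_2)\,w,
\end{equation}
where
\begin{align*}
\mathcal D_1&=\tr\big(T(J+J^{-1}-2I)\big)+\beta\big(\tr J^{-1}-k+\log\det J\big),\\
\mathcal D_2&=\zeta\cdot\big(\nabla\psi(S)-\nabla\psi(x)\big)+\beta\big(\psi(S)-\psi(x)\big)-b\cdot(S-x).
\end{align*}
Conjugation by $(Dp)^{1/2}$ turns $J$ into a positive symmetric matrix and, by \eqref{pos}, turns $T$ into a nonnegative symmetric one. Since $t+t^{-1}\ge2$ and $t^{-1}-1+\log t\ge0$ for $t>0$, we get $\mathcal D_1\ge0$.

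To estimate $\mathcal D_2$, we may take $x\in\fa^+$. For each root, put $t_0=\alpha(x)$, $t_1=\alpha(S)>0$, $s=\alpha(\zeta)$ and $\Gamma_\alpha(t)=s\coth t+\beta\log\sinh t$. Then
\[
\mathcal D_2=\sum m_\alpha\int_{t_0}^{t_1}\big(\Gamma_\alpha'(t)-\Gamma_\alpha'(t_0)\big)\,dt .
\]
From $\Gamma_\alpha'(t)=\beta j'(t)+(\beta t-s)/\sinh^2t$, we obtain
\[
\Gamma_\alpha'(t)-\Gamma_\alpha'(t_0)=\beta\big(j'(t)-j'(t_0)\big)+\beta\,\frac{t-t_0}{\sinh^2t}
+(s-\beta t_0)\Big(\frac1{\sinh^2t_0}-\frac1{\sinh^2t}\Big).
\]
By Lemma~\ref{lem2}-(i), $s\ge\beta t_0$, so none of the three terms has sign opposite to $t-t_0$. Keep only the first. Since $j''>0$, $t_0$ is bounded and $\inf\beta>0$, each integral is at least a positive constant times $\min\{1,(t_1-t_0)^2\}$. The roots span $\fa_X$, so
\[
\mathcal D_2\ge c_2\min\{1,|\pi(S-x)|^2\},
\]
where $\pi$ is the projection onto $\fa_X$ and $c_2=c_2(\Omega)>0$. On the other hand,
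\[
\Big|\int_E\chi-\int_\Omega\chi\Big|\le\int_{\Omega_0}|\chi(S)-\chi(x)|\,w\le2\int_{\Omega_0}\min\{1,|\pi(S-x)|\}\,w .
\]
The lemma follows from \eqref{deficit} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Proofs of Theorems \ref{th1}--\ref{th3}}\label{sec4}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $\Omega$ be an invariant convex domain with CMC boundary $\Sigma$. By Lemma~\ref{lem2}, $\Sigma$ is a strictly convex analytic sphere. By Lemma~\ref{lem3}, $P(E)\ge P(\Omega)$ for every invariant set $E$ of the same volume.

If equality holds, then $\int_E\chi=\int_\Omega\chi$ for all admissible $\chi$. For $d=0$, this means that $E=\Omega$. For $d\ge1$, it means that $E$ and $\Omega$ have slices of equal volume over almost every point of $X$. So $\Omega$ is the symmetrization of $E$ in the factor $\R^d$. By Proposition~\ref{rigid}, $E$ is a translate of $\Omega$ along $\R^d$, and invariance gives $E=\Omega$. This proves {\bf A} whenever $\Omega_V$ exists, and it shows that there is at most one $\Omega_V$ for each $V$.

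Let $\mathcal V$ be the set of volumes for which $\Omega_V$ exists.

\begin{claim}\label{cl3}
$\mathcal V$ contains an interval $(0,V_0)$, and $H(V)\to\infty$ as $V\to0$.
\end{claim}

In normal coordinates at $o$, the metric of $M$ blown up by the factor $1/\varepsilon$ is invariant and converges smoothly to the Euclidean one. The kernel of the Jacobi operator of the unit sphere of $T_oM$ consists of the linear functions. None of these but zero is invariant, since $K$ fixes no nonzero vector. The implicit function theorem, applied to invariant radial graphs, gives a continuous family of nearly round invariant spheres in $M$ of mean curvature $n/\varepsilon$. This proves Claim~\ref{cl3}.

\begin{claim}\label{cl4}
$\mathcal V$ is open, $\Omega_V$ depends analytically on $V$, and $H'<0$.
\end{claim}

Let $f\ne0$ be a smooth invariant function on $\Sigma=\partial\Omega_V$ with $\int_\Sigma f=0$. Apply Lemma~\ref{lem3} along an invariant volume-preserving deformation with initial normal speed $f$. At second order we get
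\[
Q(f,f)\ge2c_1\Big(\int_\Sigma f\chi\Big)^2 .
\]
The fibers of the projection $\Sigma\to X$ are $O(d)$-orbits. So $f$ is a uniform limit of multiples of admissible functions $\chi$, and the right side is positive for some $\chi$. Thus $Q(f,f)>0$.

It follows that the operator $(f,\lambda)\mapsto(Lf+\lambda,\int_\Sigma f)$, defined on invariant $C^{2,1/2}$ functions $f$ and real numbers $\lambda$, is injective. It is Fredholm of index zero, hence invertible. The analytic implicit function theorem now gives an analytic family of invariant CMC hypersurfaces near $\Sigma$, parametrized by the enclosed volume. They are convex, because $\Sigma$ is strictly convex. So they bound the domains $\Omega_V$.

Let $f$ be the normal speed of this family, and write $P=P(\Omega_V)$. Then $\int_\Sigma f=1$ and $-Lf=H'$. The function $1-Pf$ has mean zero, so
\[
0\le Q(1-Pf,1-Pf)=-\int_\Sigma q-P^2H'.
\]
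By \eqref{q}, $H'<0$. This proves Claim~\ref{cl4}.

\begin{claim}\label{cl5}
$\mathcal V=(0,\infty)$.
\end{claim}

If $k=1$, the $\Omega_V$ are geodesic balls and the claim is clear. Assume that $k\ge2$ and that $(0,V_1)\subset\mathcal V$ with $V_1<\infty$. By Claim~\ref{cl4}, as $V\uparrow V_1$ the mean curvature stays below some constant $1/\rho$. By convexity, so do all principal curvatures. Blaschke's rolling theorem shows that the section of $\Omega_V$ contains a ball of radius $\rho$. Averaging over $\W\times O(d)$, we may center this ball at the origin.

If the section also contains a point $x$, then it contains the balls of radius $\rho/2$ centered at $tx$, for $0\le t\le1/2$. All balls of that radius have $w$-measure at least a fixed positive number. Since $V<V_1$, this bounds $|x|$. Hence the $\partial\Omega_V$ are radial graphs with uniform $C^1$ bounds, which stay away from $o$. By elliptic regularity, a subsequence converges smoothly to the CMC boundary of an invariant convex domain of volume $V_1$. Together with Claims~\ref{cl3} and~\ref{cl4}, this proves Claim~\ref{cl5}.

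It remains to find the limit of $H$ at infinity. The function $\mathcal I(V)=P(\Omega_V)$ satisfies $\mathcal I'=H$, so it is concave and $\lim H(V)=\lim\mathcal I(V)/V$ as $V\to\infty$. The Busemann function in the direction of $\sum m_\alpha\alpha$ has unit gradient and Laplacian $h$. Therefore $\mathcal I(V)\ge hV$ (compare~\cite{wang}). The geodesic balls centered at $o$ are invariant, and their volumes grow at the exponential rate $h$. So the ratio of perimeter to volume has lower limit at most $h$ along these balls. By {\bf A}, $\lim\mathcal I(V)/V\le h$. Hence $H(V)\downarrow h$, which completes the proof of {\bf B}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $E^0\subset M$ have volume $V$. Symmetrize it successively in each factor, including $\R^d$ if $d\ge1$, to obtain sets $E^1,\dots,E^m$. Symmetrization in one factor commutes with the isometries of the others. So $E^m$ is invariant. By \eqref{schwarz} and Theorem~\ref{th1},
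\[
P(E^0)\ge P(E^1)\ge\dots\ge P(E^m)\ge P(\Omega_V).
\]
Thus $\Omega_V$ is isoperimetric.

If $E^0$ is isoperimetric too, all these inequalities are equalities, and $E^m=\Omega_V$ by Theorem~\ref{th1}-{\bf A}. Whenever $E^i$ is congruent to $\Omega_V$, it is strictly convex, and Proposition~\ref{rigid} shows that $E^{i-1}$ is congruent to it. By descending induction, $E^0$ is congruent to $\Omega_V$. The assertions on the profile follow from $\mathcal I'=H$ and Theorem~\ref{th1}-{\bf B}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $\Omega$ be a convex domain with CMC boundary. After an isometry, its center of mass is $o$. We use Alexandrov reflection as in~\cite{hh}. Take a geodesic through $o$ in one factor. The hyperplanes of that factor orthogonal to it, multiplied by the remaining factors, foliate $M$, and the reflection in each leaf is an isometry. Alexandrov's argument shows that $\Omega$ is symmetric about one leaf. This leaf must contain the center of mass $o$.

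The reflections obtained in this way generate the full orthogonal group of each factor, so $\Omega$ is invariant. By Theorem~\ref{th1}, $\Omega=\Omega_V$ for some $V$, and $V\mapsto H(V)$ is a bijection onto $(h,\infty)$. By Theorem~\ref{th2}, $\Omega$ is isoperimetric, and so its boundary is stable.
\end{proof}

\end{document}
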